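\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\ga{\gamma}
\def\De{\Delta}
\def\cM{\mathcal M}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\def\la{\langle}
\def\ra{\rangle}

\title{Uniqueness of maximizers for higher order Gagliardo--Nirenberg--Sobolev inequalities and for the associated problems under constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximizers of the Gagliardo--Nirenberg--Sobolev inequality of order $s>1$, that is, the ground states of $(-\De)^sQ+Q=|Q|^{q-2}Q$. No maximum principle is available in this range. We prove that the ground state of the cubic biharmonic equation $\De^2Q+Q=Q^3$ is unique up to sign and translation, and nondegenerate, in every dimension $N\le4$. This includes the mass-critical case $N=4$. For every even $q$, we prove the same result on the line for $1<s\le2$, and in high dimensions for all orders which exceed the critical one by a multiple of $\sqrt N$. Radial symmetry and uniqueness then follow for the nearby non-even exponents. As an application, we classify the maximizers of the corresponding problems under inhomogeneous constraints.
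\end{abstract}

\section{Introduction}
Let $N\ge1$, $q>2$ and $s>s_q:=N(q-2)/(2q)$, so that the embedding $H^s(\R^N)\hookrightarrow L^q(\R^N)$ is subcritical. Functions on the physical space are real valued, and $\widehat u(\xi)=\int e^{-ix\cdot\xi}u(x)\,dx$. For $\beta,\ga>0$, consider the problem
\begin{equation}\label{constr}
S_{N,s,\ga,\beta,q}=\sup\Big\{\|u\|_2^2+\beta\|u\|_q^q\ :\ \|u\|_2^\ga+\|(-\De)^{\frac s2}u\|_2^\ga=1\Big\}.
\end{equation}
Problems of this kind arose in Ishiwata's work on the Moser--Trudinger inequality \cite{Ishi}, and the first order case was studied by Ishiwata and Wadade \cite{IW}. Nguyen \cite{Ng} determined when \eqref{constr} is attained, for $s<N/2$, by reducing it to a function of one variable. His argument shows that the maximizers are rescaled maximizers of the Gagliardo--Nirenberg--Sobolev quotient
\begin{equation}\label{GNS}
\cS_{N,s,q}=\sup_{u\in H^s(\R^N)\setminus\{0\}}\frac{\|u\|_q^q}{\|(-\De)^{\frac s2}u\|_2^{\theta q}\,\|u\|_2^{(1-\theta)q}},\qquad \theta=\frac{s_q}s.
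\end{equation}
This supremum is attained \cite{BFV}. What remains is to identify its maximizers.

We write $\|u\|^2=\|u\|_2^2+\|(-\De)^{s/2}u\|_2^2$, denote the associated scalar product by $\la\cdot,\cdot\ra$, and put
\[
K=\sup_{\|u\|=1}\|u\|_q^q .
\]
Inserting \eqref{GNS} and optimizing over dilations, we see that $u$ is a maximizer for $K$ if and only if it is a maximizer for \eqref{GNS} with
\begin{equation}\label{mass}
\|(-\De)^{\frac s2}u\|_2^2=\theta,\qquad \|u\|_2^2=1-\theta.
\end{equation}
The functions $Q=K^{-1/(q-2)}u$ are then the ground states (the nontrivial solutions of least action) of
\begin{equation}\label{NLS}
(-\De)^sQ+Q=|Q|^{q-2}Q\quad\text{in }\R^N.
\end{equation}

The ground state is unique for $s=1$ by Kwong's theorem \cite{Kw}. For $s<1$, uniqueness is due to Frank and Lenzmann \cite{FL} and to Frank, Lenzmann and Silvestre \cite{FLS}. More recently, Jiang, Zeng and Zhou \cite{JZZ} treated all positive solutions on the line for $s<1$, and Lu \cite{Lu} proved uniqueness for the Hardy--Littlewood--Sobolev inequality. In all these problems the solution is positive, and so is the kernel of the underlying integral operator.

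For $s>1$, the Green function of $(-\De)^s+1$ changes sign, and the P\'olya--Szeg\"o principle is lost. The main example is the biharmonic equation, $s=2$. Its ground states have oscillating tails. They govern global existence and blow-up for the biharmonic Schr\"odinger equation \cite{FIP,BFM,BL}, and for $N=1$, $q=4$ they model the pure-quartic solitons of optics \cite{BR}. Uniqueness results are available for certain equations with an additional, dominant, second order term \cite{AT,BCSN}, whose solutions are positive. To our knowledge, uniqueness for $\De^2Q+Q=|Q|^{q-2}Q$ has remained open. The main structural result for $s>1$ is the following one.

\begin{theorem}[Lenzmann and Sok \cite{LS}]\label{LS}
Let $q\ge4$ be an even integer and $s>s_q$. After a translation and a multiplication by a constant, every maximizer for \eqref{GNS} has a nonnegative, radial and nonincreasing Fourier transform.
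\end{theorem}

Our main result is the following theorem.

\begin{theorem}\label{main}
Let $q\ge4$ be an even integer. There is $\Lambda_q\geq1$ with the following property. Suppose that one of the following conditions holds:
\begin{description}
\item (1) $s=2$, $q=4$ and $N\in\{2,3,4\}$;
\item (2) $N=1$ and $1<s\le2$;
\item (3) $N\ge\Lambda_q$ and $s\ge s_q+\Lambda_q\sqrt N$.
\end{description}
Then \eqref{NLS} has a unique ground state $Q$ up to sign and translation. The maximizers for \eqref{GNS} are exactly the functions $cQ(\lambda(x-x_0))$ with $c\ne0$, $\lambda>0$ and $x_0\in\R^N$. Moreover, $Q$ is nondegenerate: in $H^s(\R^N)$,
\[
\ker\big((-\De)^s+1-(q-1)|Q|^{q-2}\big)=\operatorname{span}\{\partial_1Q,\dots,\partial_NQ\}.
\]
\end{theorem}

Cases (1) and (2) settle the cubic biharmonic equation in all the dimensions in which it is mass-subcritical or mass-critical. Case (2) continues the theorem of \cite{FL} beyond $s=1$ for even $q$. Case (3) covers all $s\ge N/2$ when $N$ is large, and all but a fraction $O(N^{-1/2})$ of the interval $s_q<s<N/2$ considered in \cite{Ng}.

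If $q$ is not even, Theorem \ref{LS} does not apply, and radial symmetry itself is in question. Nondegeneracy yields it on open intervals of exponents.

\begin{theorem}\label{near}
Let $(N,s,q_0)$ satisfy the assumptions of Theorem \ref{main}. For every real $q$ close enough to $q_0$, the maximizers for \eqref{GNS} are radial about some point, and all the conclusions of Theorem \ref{main} hold.
\end{theorem}

We can now answer the question from which we started.

\begin{theorem}\label{classify}
Let $(N,s,q)$ be as in Theorem \ref{main} or Theorem \ref{near}, and let $\beta,\ga>0$. If \eqref{constr} is attained, then there is a unique pair $c,\lambda>0$ such that its maximizers are exactly the functions $\pm cQ(\lambda(x-x_0))$, $x_0\in\R^N$.
\end{theorem}

The proof of Theorem \ref{main} does not count nodes and does not use continuation in a parameter. In case (1), two distinct maximizers, or a maximizer and a radial zero mode, produce two orthonormal radial functions $e_1,e_2$. The Euler--Lagrange equation forces the density $e_1^2+e_2^2$ to be large, while Bessel's inequality bounds it by an explicit function. We show that these two facts are incompatible. The resulting numerical inequalities involve only elementary constants and can be checked by hand. In case (2), we glue the halves of two maximizers. In case (3), we show that the radial Sobolev embedding is close to an operator of rank one.

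Several ingredients have well-known antecedents. Bounds for densities of orthonormal systems in Sobolev spaces go back to Lieb \cite{Lieb}. Positivity in Fourier variables was used in the spectral theory of solitary waves by Albert \cite{Al}. Gluing arguments for fourth order equations appear in \cite{KV}, and the effect of reflections on fractional energies was studied in \cite{LM}.

The paper is organized as follows. In \S2 we reduce Theorem \ref{main} to radial functions and prove case (1). Cases (2) and (3) are proved in \S3. Theorems \ref{near} and \ref{classify} are proved in \S4, and \S5 lists the cases which remain open.

\section{Proof of Theorem \ref{main}: the biharmonic case}
In \S2 and \S3, $q\ge4$ is even and $s>\max\{1,s_q\}$. We write $w(\xi)=1+|\xi|^{2s}$, and $\omega_k$ is the area of the unit sphere of $\R^{k+1}$, with $\omega_0=2$.

Let $\cM$ be the set of maximizers for $K$ whose Fourier transform is nonnegative, radial and nonincreasing. By Theorem \ref{LS}, every maximizer for $K$ belongs to $\cM$ up to sign and translation. Each $u\in\cM$ satisfies
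\begin{equation}\label{EL}
K\la u,v\ra=\int u^{q-1}v\,dx\qquad\text{for all }v\in H^s(\R^N).
\end{equation}
The usual subcritical bootstrap gives $u\in L^\infty\cap H^{2s}$. Put
\[
\cQ_u(\psi)=K\|\psi\|^2-(q-1)\int u^{q-2}\psi^2\,dx,
\]
and let $L_u$ be the operator associated with this form. It is $K$ times the operator in Theorem \ref{main}. Since $2s>s+1$, we have $\partial_iu\in H^s$, and $L_u\partial_iu=0$. We first dispose of the nonradial modes.

\begin{lemma}\label{odd}
Let $u\in\cM$ and let $e$ be a unit vector. If $\psi\in H^s(\R^N)$ is odd with respect to the hyperplane $e^\perp$, then $\cQ_u(\psi)\ge0$, with equality only for multiples of $\partial_eu$. Consequently, every element of $\ker L_u$ is the sum of a radial element and a linear combination of the $\partial_iu$.
\end{lemma}
\begin{proof}
Let $\phi=\widehat u$. By \eqref{EL}, $w\phi$ is a positive multiple of the convolution power $\phi^{*(q-1)}$. The support of $\phi$ therefore cannot be a ball of finite radius, so $\phi>0$. Since $\phi^{*(q-1)}$ is radially nonincreasing and $w$ is strictly increasing, $\phi$ is strictly decreasing. Hence so is $W=(q-1)(2\pi)^{-N}\widehat{u^{q-2}}$, which is a positive multiple of $\phi^{*(q-2)}$.

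Let $H=\{\xi\cdot e>0\}$, and let $\eta'$ be the reflection of $\eta$ in $e^\perp$. The kernel $k(\xi,\eta)=W(\xi-\eta)-W(\xi-\eta')$ is symmetric and positive on $H\times H$. The equation $L_u\partial_eu=0$ says that the positive function $\chi=(\xi\cdot e)\phi$ satisfies $Kw\chi=\int_Hk(\cdot,\eta)\chi(\eta)\,d\eta$ on $H$. Expanding the square, we obtain
\[
(2\pi)^N\cQ_u(\psi)=\iint_{H\times H}k(\xi,\eta)\chi(\xi)\chi(\eta)\Big|\frac{\widehat\psi(\xi)}{\chi(\xi)}-\frac{\widehat\psi(\eta)}{\chi(\eta)}\Big|^2d\xi\, d\eta .
\]
This proves the first assertion.

Now let $\psi\in\ker L_u$ be orthogonal in $L^2$ to every $\partial_iu$. Its odd part with respect to $e^\perp$ lies in $\ker L_u$, so it is a multiple of $\partial_eu$. It is also orthogonal to $\partial_eu$, so it vanishes. Since $e$ is arbitrary, $\psi$ is radial.
\end{proof}

Theorem \ref{main} is thus reduced to two statements:
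\begin{description}
\item (U) $\cM$ has only one element;
\item (N) if $u\in\cM$, then $\ker L_u$ contains no nonzero radial function.
\end{description}
We shall use that every $\psi\in\ker L_u$ satisfies
\begin{equation}\label{zero}
\la u,\psi\ra=0,\qquad (q-1)\int u^{q-2}\psi^2\,dx=K\|\psi\|^2 .
\end{equation}
These identities follow by testing $L_u\psi=0$ with $u$ and with $\psi$, and using \eqref{EL}.

Let $j(r)$ be the mean of $e^{irx_1}$ over the unit sphere of $\R^N$. A radial $f\in H^s(\R^N)$ satisfies
\begin{equation}\label{Hankel}
f(x)=(2\pi)^{-N}\int\widehat f(\xi)\,j(|x||\xi|)\,d\xi,\qquad x\ne0 .
\end{equation}
The right side is the scalar product $\la f,k_x\ra$, where $\widehat{k_x}(\xi)=j(|x||\xi|)/w(\xi)$. So if $e_1,e_2$ are radial and orthonormal in $H^s(\R^N)$, Bessel's inequality gives
\begin{equation}\label{Bessel}
e_1(x)^2+e_2(x)^2\le G(x):=(2\pi)^{-N}\int\frac{j(|x||\xi|)^2}{w(\xi)}\,d\xi .
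\end{equation}

For the rest of this section, $s=2$, $q=4$ and $N\in\{2,3,4\}$, so that $\theta=N/8$. We call $V$ \emph{admissible} if it is radial, $V\in L^1\cap L^2$, $V\ge0$ and $\widehat V\ge0$. The next lemma is the key step.

\begin{lemma}\label{criterion}
Suppose that $A,B\ge0$ satisfy
\begin{equation}\label{AB}
\int VG\,dx\le A\|V\|_1+B\|V\|_2\qquad\text{for every admissible }V.
\end{equation}
Put $c_0=(1-N/8)A/K$ and $c_1=B/\sqrt K$. If
\begin{equation}\label{test}
c_0+\tfrac34c_1<1,
\end{equation}
then {\rm(U)} and {\rm(N)} hold.
\end{lemma}
\begin{proof}
Suppose that $\psi\in\ker L_u$ is radial and $\|\psi\|=1$. The function $V=u^2$ is admissible, with $\|V\|_1=1-N/8$ by \eqref{mass}, and $\|V\|_2=\sqrt K$. From \eqref{zero}, \eqref{Bessel} and \eqref{AB} we get
\[
\frac43=\frac1K\int V(u^2+\psi^2)\,dx\le c_0+c_1\le\frac43\Big(c_0+\frac34c_1\Big).
\]
This contradicts \eqref{test} and proves (N).

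Suppose next that $u_1\ne u_2$ belong to $\cM$. The functions $a=(u_1+u_2)/2$ and $b=(u_1-u_2)/2$ are nonzero and orthogonal. Put $\sigma_1=\|a\|^2$ and $\sigma_2=\|b\|^2$, so that $\sigma_1+\sigma_2=1$, and let
\[
X=\frac1K\int a^4dx,\qquad Y=\frac1K\int a^2b^2dx,\qquad Z=\frac1K\int b^4dx .
\]
Take the sum and the difference of the equations \eqref{EL} for $u_1$ and $u_2$, and test them with $a$ and $b$ respectively. This gives
\[
\sigma_1=X+3Y,\qquad \sigma_2=3Y+Z,\qquad X+6Y+Z=1 .
\]
Since $XZ\ge Y^2$, we have $Y\le1/8$ and
\[
\sigma_1\sigma_2=XZ+3Y(X+Z)+9Y^2\ge Y(3-8Y).
\]
The function $V=a^2+b^2=(u_1^2+u_2^2)/2$ is admissible. It satisfies $\|V\|_1=1-N/8$ and $\|V\|_2=v\sqrt K$, where $v=\sqrt{1-4Y}\in[1/\sqrt2,1]$. Moreover,
\[
T:=\frac1K\int V\Big(\frac{a^2}{\sigma_1}+\frac{b^2}{\sigma_2}\Big)dx=2-\frac{2Y}{\sigma_1\sigma_2}\ge2-\frac2{3-8Y}=\frac{4v^2}{1+2v^2}.
\]
On $[1/\sqrt2,1]$, the last expression is at least $1$ and at least $4v/3$. Hence \eqref{Bessel} and \eqref{AB} yield
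\[
T\le c_0+c_1v\le\big(c_0+\tfrac34c_1\big)T .
\]
This again contradicts \eqref{test}, and (U) follows.
\end{proof}

To find $A$ and $B$, we pass to Fourier variables, where $G$ is an elementary function. We write $\widehat V(\rho)$ for the value of $\widehat V$ on the sphere of radius $\rho$. Define
\[
P_N(t)=\frac{\omega_{N-2}}{2\pi^N}\int_t^\infty\Big(1-\frac{t^2}{\rho^2}\Big)^{\frac{N-3}2}\frac{d\rho}{1+\rho^4},\qquad t>0.
\]

\begin{lemma}\label{split}
Suppose that $P_N\le F_1+F_2$ with $F_1,F_2\ge0$. Then \eqref{AB} holds with
\[
A=\int_0^\infty F_1(t)\,t^{N-2}dt,\qquad B^2=\frac{\pi^N}{\omega_{N-1}}\int_0^\infty F_2(t)^2\,t^{N-3}dt .
\]
\end{lemma}
\begin{proof}
The integral $\int V(x)j(\rho|x|)^2dx$ is the mean of $\widehat V(\rho|\zeta-\zeta'|)$ over independent uniformly distributed unit vectors $\zeta,\zeta'$. The variable $y=|\zeta-\zeta'|/2$ has the density
\[
2^{N-1}\frac{\omega_{N-2}}{\omega_{N-1}}\,y^{N-2}(1-y^2)^{\frac{N-3}2}\quad\text{on }(0,1).
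\]
The substitution $t=\rho y$ and Tonelli's theorem give
\[
\int VG\,dx=\int_0^\infty\widehat V(2t)\,P_N(t)\,t^{N-2}dt .
\]
For the term containing $F_1$, we use $0\le\widehat V\le\|V\|_1$. For the term containing $F_2$, we use the Cauchy--Schwarz inequality and the identity $\|V\|_2^2=\pi^{-N}\omega_{N-1}\int_0^\infty\widehat V(2t)^2t^{N-1}dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (1)]
We verify \eqref{test}. The test function $e^{-|x|^2/5}$ gives
\begin{equation}\label{gauss}
\frac1K\le(5\pi)^{\frac N2}\Big(1+\frac{N(N+2)}{25}\Big)^2 .
\end{equation}
In each dimension, we take $F_1=0$ and $F_2=P_N$ for $t>1/4$. It remains to choose $F_1$ and $F_2$ on $(0,1/4]$.

\medskip
\noindent\emph{The case $N=2$.} The substitution $\rho^2=t^2+v^2$ gives
\[
P_2(t)=\frac1{\pi^2}\int_0^\infty\frac{dv}{1+(t^2+v^2)^2}=\frac1{2\pi}\operatorname{Im}(t^2-i)^{-\frac12}.
\]
Hence $P_2\le P_2(0)=1/(2\sqrt2\pi)$, and
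\[
P_2(t)^2=\frac1{8\pi^2}\Big(\frac1{\sqrt{1+t^4}}-\frac{t^2}{1+t^4}\Big).
\]
Take $F_1=(1-4t)P_2(0)$ and $F_2=4tP_2(0)$ on $(0,1/4]$. Then
\[
A=\frac1{16\sqrt2\,\pi},\qquad B^2=\frac{1+\operatorname{arsinh}16-\arctan16}{32\pi}.
\]

\medskip
\noindent\emph{The case $N=3$.} Here $P_3=\pi^{-2}E$, where $E(t)=\int_t^\infty(1+\rho^4)^{-1}d\rho$. With $E_0=E(0)=\pi/(2\sqrt2)$, we have
\[
E_0-t\le E(t)\le E_0-t+t^5/5 .
\]
By Fubini's theorem and the formula $\arctan\rho^2=\int_0^1\rho^2(1+y^2\rho^4)^{-1}dy$,
\[
\int_0^\infty E^2dt=\int_0^\infty\frac{\arctan\rho^2}{1+\rho^4}\,d\rho=E_0\int_0^1\frac{1-\sqrt y}{1-y^2}\,dy=E_0\Big(\frac\pi4-\frac{\log2}2\Big).
\]
Take $\pi^2F_1=E_0(1-4t)+t^5/5$ and $\pi^2F_2=(4E_0-1)t$ on $(0,1/4]$. Using the lower bound for $E$ on this interval, we find
\begin{align*}
A&=\frac1{\pi^2}\Big(\frac{E_0}{96}+\frac1{35\cdot4^7}\Big),\\
B^2&\le\frac1{4\pi^2}\Big[E_0\Big(\frac\pi4-\frac{\log2}2\Big)-\frac{E_0^3-(E_0-\frac14)^3}3+\frac{(E_0-\frac14)^2}{12}\Big].
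\end{align*}

\medskip
\noindent\emph{The case $N=4$.} The substitution $\rho^2=t^2+v^2$ gives
\[
P_4(t)=\frac2{\pi^3}\operatorname{Re}\int_0^\infty\Big(\frac{v^2}{v^2+t^2}-\frac{v^2}{v^2+t^2+i}\Big)dv=\frac{D(t)}{\pi^2},
\]
where
\[
D(t)=\operatorname{Re}\sqrt{t^2+i}-t=\Big(\frac{\sqrt{1+t^4}+t^2}2\Big)^{\frac12}-t .
\]
In particular, $1/\sqrt2-t\le D(t)\le1/\sqrt2-t+t^2/2$. Setting $t^2=\sinh z$ and then $y=\sqrt{1-e^{-2z}}$, we obtain
\[
\int_0^\infty D(t)^2\,t\,dt=\frac18\int_0^1\frac{y(2-y^2)}{(1+y)^2}\,dy=\frac{1-\log2}8 .
\]
Take $\pi^2F_1=(1-4t)/\sqrt2+t^2/2$ and $\pi^2F_2=(2\sqrt2-1)t$ on $(0,1/4]$. Then
\begin{align*}
A&=\frac1{\pi^2}\Big(\frac1{768\sqrt2}+\frac1{10240}\Big),\\
B^2&\le\frac1{2\pi^2}\Big[\frac{1-\log2}8-\Big(\frac1{64}-\frac{\sqrt2}{192}+\frac1{1024}\Big)+\frac{(2\sqrt2-1)^2}{1024}\Big].
\end{align*}

\medskip
These expressions and \eqref{gauss} give the following upper bounds.
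\[
\begin{array}{c|c|c|c|c|c}
N&1/K&A&B^2&c_0&\frac34c_1\\ \hline
2&27.4&0.0141&0.0295&0.290&0.675\\
3&159.4&0.00118&0.00773&0.118&0.833\\
4&948&0.000104&0.001641&0.050&0.936
\end{array}
\]
In each row, the last two entries add up to less than $1$. So Lemma \ref{criterion} applies.
\end{proof}

\section{Proof of Theorem \ref{main}: the line and high dimensions}
We begin with $N=1$, where radial means even. For an even function $d$, let $d^o(x)=\operatorname{sgn}(x)\,d(x)$.

\begin{lemma}\label{flip}
Let $1<s\le2$, and let $d\in H^s(\R)$ be even with $d(0)=0$. Then $d^o\in H^s(\R)$ and $\|d^o\|\le\|d\|$. If $s<2$ and $d\ne0$, the inequality is strict.
\end{lemma}
\begin{proof}
The function $v=d'$ is odd. Since $d(0)=0$, the derivative of $d^o$ is the even function $v_e=\operatorname{sgn}(x)v$. If $s=2$, then $v$ is continuous and $v(0)=0$, so that $d^o\in H^2$ and $\|d^o\|=\|d\|$.

If $s<2$, then $\|(-\De)^{s/2}d\|_2^2$ is a positive multiple of
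\[
[v]^2=\iint_{\R^2}\frac{(v(x)-v(y))^2}{|x-y|^{2s-1}}\,dx\,dy .
\]
We have $[v_e]<\infty$, because $x+y\ge|x-y|$ for $x,y>0$. Splitting $\R^2$ into quadrants, we get
\[
[v]^2-[v_e]^2=8\int_0^\infty\!\!\int_0^\infty\frac{v(x)v(y)}{(x+y)^{2s-1}}\,dx\,dy=c\int_0^\infty t^{2s-2}\Big(\int_0^\infty e^{-tx}v(x)\,dx\Big)^2dt
\]
with $c>0$. The integrals converge absolutely since $[v]$ and $[v_e]$ are finite. The right side is positive unless $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (2)]
Let $u_1,u_2\in\cM$. Their Fourier transforms are positive, so $\kappa=u_1(0)/u_2(0)>0$. Put $a=(u_1+\kappa u_2)/2$ and $d=(u_1-\kappa u_2)/2$. The function $f=a+d^o$ equals $u_1$ on $(0,\infty)$ and $\kappa u_2$ on $(-\infty,0)$. By parity and Lemma \ref{flip},
\[
\|f\|^2=\|a\|^2+\|d^o\|^2\le\|a\|^2+\|d\|^2=\frac{1+\kappa^2}2 .
\]
On the other hand,
\[
\|f\|_q^q=K\,\frac{1+\kappa^q}2\ge K\Big(\frac{1+\kappa^2}2\Big)^{\frac q2}.
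\]
By the definition of $K$, both inequalities are equalities. Hence $\kappa=1$, $\|d^o\|=\|d\|$, and $f$ is a maximizer. If $s<2$, it follows that $d=0$. If $s=2$, then $f$ and $u_1$ solve the same fourth order differential equation and agree on a half-line. So $f=u_1$, and again $u_1=u_2$. This proves (U).

Suppose that $\psi\in\ker L_u$ is even and nonzero. Choose $c$ such that $d=\psi-cu$ vanishes at $0$. By \eqref{zero}, $d\ne0$. Lemmas \ref{odd} and \ref{flip} give
\[
0\le\cQ_u(d^o)\le\cQ_u(d)=-(q-2)Kc^2\le0 .
\]
If $s<2$, the second inequality is strict, which is absurd. If $s=2$, then $d^o$ is a nonzero multiple of $u'$. But $(d^o)'(0)=0$, whereas $u''(0)=-\frac1{2\pi}\int\xi^2\widehat u\,d\xi<0$. This contradiction proves (N).
\end{proof}

We turn to high dimensions. Put
\[
\kappa=N/q,\qquad J(t)=e^{\kappa t}j(e^t),\quad t\in\R .
\]

\begin{lemma}\label{Jlemma}
There is an absolute constant $C$ such that $\|J'\|_{L^q(\R)}\le C\sqrt N\,\|J\|_{L^q(\R)}$ for all $N\ge24$ and all even $q\ge4$.
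\end{lemma}
\begin{proof}
Let $\nu=N/2-1$. Recall from \cite{Wa} that $j(r)=\prod_k(1-r^2/z_k^2)$, where $z_1<z_2<\cdots$ are the positive zeros of the Bessel function of order $\nu$. Recall also that $y(t)=j(e^t)$ solves $y''+2\nu y'+e^{2t}y=0$.

For $t<\log z_1$, the function $p=-y'/y$ is a power series in $e^{2t}$ with positive coefficients. It is therefore convex, and it increases from $0$ to $\infty$. It satisfies
\[
p'=e^{2t}-2\nu p+p^2,\qquad p''=2e^{2t}-2(\nu-p)p' .
\]
Since $p''\ge0$, we get $(\nu-p)p'\le e^{2t}\le p'+\nu^2$. Let $\kappa_1=N/3$, and define $t_0<t_1$ by $p(t_0)=\kappa$ and $p(t_1)=\kappa_1$. As $\nu-1-\kappa_1\ge N/12$, it follows that
\begin{equation}\label{pbound}
p'\le3N\quad\text{on }(-\infty,t_1],\qquad e^{t_1}\le N .
\end{equation}

On $(-\infty,t_1]$ we have $J>0$ and $J'=(\kappa-p)J$. We integrate the identity
\[
\big(J^q(p-\kappa)^{q-1}\big)'=-q(J')^q+(q-1)\,p'J^2(J')^{q-2}
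\]
over this half-line. The boundary term at $t_1$ is positive. So \eqref{pbound} and H\"older's inequality give
\[
\|J'\|_{L^q(-\infty,t_1)}\le\sqrt{3N}\,\|J\|_{L^q(\R)} .
\]

It remains to estimate the oscillating tail. Put $\delta=\kappa_1-\kappa$, so that $2\le N/12\le\delta\le N$. By \eqref{pbound},
\[
\log\frac{J(t_0)}{J(t_1)}=\int_{t_0}^{t_1}(p-\kappa)\,dt\ge\frac{\delta^2}{6N}\ge\frac N{864}.
\]
Also $J(t)\ge e^{\kappa(t-t_0)}J(t_0)$ for $t\le t_0$, whence $J(t_0)\le N^{1/q}\|J\|_{L^q(\R)}$. The function $Y=e^{\delta t}J$ solves
\[
Y''+2(\nu-\kappa_1)Y'+DY=0,\qquad D(t)=e^{2t}-\kappa_1(2\nu-\kappa_1),
\]
with $Y'(t_1)=0$ and $D(t_1)=p'(t_1)>0$. Differentiation shows that $Y^2+(Y')^2/D$ is nonincreasing on $[t_1,\infty)$. Hence $|Y|\le Y(t_1)$ and $|Y'|\le e^tY(t_1)$ on this interval, and
\[
|J'(t)|\le(e^t+\delta)e^{-\delta(t-t_1)}J(t_1)\le2Ne^{-(t-t_1)}J(t_1).
\]
Therefore $\|J'\|_{L^q(t_1,\infty)}\le2N^{5/4}e^{-N/864}\|J\|_{L^q(\R)}$, which completes the proof.
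\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (3)]
Let $\mu$ be the probability measure on $\R$ whose density is proportional to $e^{2s_q\tau}/(1+e^{2s\tau})$. We have $\int_\R e^{a\tau}(1+e^{2s\tau})^{-1}d\tau=\pi/(2s\sin\frac{\pi a}{2s})$ for $0<a<2s$. Differentiating the logarithm of this integral twice at $a=2s_q$, we find that the standard deviation of $\mu$ is
\[
\sigma=\frac{\pi}{2s\sin(\pi s_q/s)}\le\frac\pi{4\min\{s_q,\,s-s_q\}} .
\]
Since $s_q\ge N/4$, condition (3) gives $\sigma\le\pi/\sqrt{\Lambda_qN}$. Taking $\Lambda_q\ge24$ and using Lemma \ref{Jlemma}, we obtain
\[
\epsilon:=\sigma\,\|J'\|_{L^q(\R)}/\|J\|_{L^q(\R)}\le C\pi/\sqrt{\Lambda_q}.
\]
We fix $\Lambda_q$ so large that $\epsilon<1/2$ and
\begin{equation}\label{eps}
(q-1)(2\sqrt\epsilon+\epsilon)^2<(1-\epsilon)^2 .
\end{equation}

To a radial $f\in H^s(\R^N)$ we associate the function $\varphi(\tau)=c\,e^{\kappa\tau}w(e^\tau)\widehat f(e^\tau)$. Since $N-2\kappa=2s_q$, the constant $c>0$ can be chosen so that $f\mapsto\varphi$ is an isometry onto $L^2(\mu)$. By \eqref{Hankel}, $e^{\kappa t}f(e^t)$ is a fixed multiple of
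\[
\mathcal T\varphi(t)=\frac1{\|J\|_{L^q(\R)}}\int J(t+\tau)\varphi(\tau)\,d\mu(\tau).
\]
Hence $\|f\|_q$ is a fixed multiple of $\|\mathcal T\varphi\|_{L^q(\R)}$. Let $\bar\tau$ be the mean of $\mu$. We have $\|J(\cdot+\tau)-J(\cdot+\bar\tau)\|_{L^q}\le|\tau-\bar\tau|\,\|J'\|_{L^q}$. The inequalities of Minkowski and Cauchy--Schwarz then give
\begin{equation}\label{rankone}
\Big|\,\|\mathcal T\varphi\|_{L^q}-\Big|\int\varphi\,d\mu\Big|\,\Big|\le\epsilon\|\varphi\|_{L^2(\mu)} .
\end{equation}
In particular, the norm $m$ of $\mathcal T:L^2(\mu)\to L^q(\R)$ is at least $1-\epsilon$.

An element of $\cM$ corresponds to a nonnegative unit vector $\varphi$ with $\|\mathcal T\varphi\|_{L^q}=m$. By \eqref{rankone}, $\int\varphi\,d\mu\ge1-2\epsilon$, and so $\|\varphi-1\|_{L^2(\mu)}\le2\sqrt\epsilon$.

Let $\varphi_1,\varphi_2$ be two such vectors, and put $d=\varphi_1-\varphi_2$. Since $d$ is orthogonal to $\varphi_1+\varphi_2$,
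\[
\Big|\int d\,d\mu\Big|=\Big|\int d\,\Big(1-\frac{\varphi_1+\varphi_2}2\Big)d\mu\Big|\le2\sqrt\epsilon\,\|d\|_{L^2(\mu)} .
\]
By \eqref{rankone}, this implies $\|\mathcal Td\|_{L^q}\le(2\sqrt\epsilon+\epsilon)\|d\|_{L^2(\mu)}$. We subtract the two Euler--Lagrange equations, test with $d$, and use H\"older's inequality:
\begin{equation}\label{contr}
m^q\|d\|_{L^2(\mu)}^2=\int_\R\big((\mathcal T\varphi_1)^{q-1}-(\mathcal T\varphi_2)^{q-1}\big)\mathcal Td\,dt\le(q-1)m^{q-2}\|\mathcal Td\|_{L^q}^2 .
\end{equation}
In view of \eqref{eps}, $d=0$. This proves (U).

Finally, let $d$ correspond to a radial element of $\ker L_u$, and let $\varphi$ correspond to $u$. By \eqref{zero}, $d$ is orthogonal to $\varphi$, so the same bound for $\|\mathcal Td\|_{L^q}$ holds. The inequality between the two extreme terms of \eqref{contr} follows from \eqref{zero} and H\"older's inequality. Hence $d=0$, and (N) is proved.
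\end{proof}

\section{Proof of Theorems \ref{near} and \ref{classify}}
\begin{proof}[Proof of Theorem \ref{near}]
Let $u$ be the element of $\cM$ for the exponent $q_0$, and let $K_q$ denote the constant $K$ for the exponent $q$. Let $q_k\to q_0$, and let $u_k$ be maximizers for $K_{q_k}$.

As $q\to q_0$, we have $\|f\|_q^q\to\|f\|_{q_0}^{q_0}$ uniformly on the unit sphere of $H^s$. Hence $K_{q_k}\to K_{q_0}$, and $(u_k)$ is a maximizing sequence for $K_{q_0}$. Such sequences are precompact up to translations, by concentration--compactness \cite{Lions,BFV}. By Theorem \ref{main}, we may therefore choose signs and translations so that $u_k\to u$ in $H^s$. Choosing the translation which minimizes $\|u_k-u\|_2$, we also have
\begin{equation}\label{orth}
\int u_k\,\partial_iu\,dx=0,\qquad i=1,\dots,N .
\end{equation}

Let $(v_k)$ be another sequence with the same properties, and suppose that $v_k\ne u_k$ along a subsequence. Then $d_k=(u_k-v_k)/\|u_k-v_k\|$ solves
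\[
K_{q_k}\big((-\De)^s+1\big)d_k=V_kd_k,\qquad V_k=(q_k-1)\int_0^1|tu_k+(1-t)v_k|^{q_k-2}dt .
\]
Here $V_k\to(q_0-1)u^{q_0-2}$ in $L^{q_0/(q_0-2)}$. A subsequence of $(d_k)$ converges weakly to some $d\in\ker L_u$. Passing to the limit in $K_{q_k}=\int V_kd_k^2\,dx$, with the help of Rellich's theorem, we see that $d\ne0$. By \eqref{orth}, $d$ is orthogonal in $L^2$ to every $\partial_iu$. This contradicts the nondegeneracy of $u$. Hence $v_k=u_k$ for large $k$, which proves uniqueness for $q$ near $q_0$.

The same argument applies to $v_k=u_k\circ R_k$, for any orthogonal matrices $R_k$. So $u_k$ is radial for large $k$. Finally, the same limit shows that, for large $k$, no nonzero element of $\ker L_{u_k}$ is orthogonal to every $\partial_iu$. Thus this kernel has dimension at most $N$, and it is spanned by the $\partial_iu_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
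We use the reduction of \cite{Ng}. Let $u$ satisfy the constraint in \eqref{constr}, and put $\tau=\|(-\De)^{s/2}u\|_2^\ga\in(0,1)$. With $a=2/\ga$, $b=\theta q/\ga$ and $d=(1-\theta)q/\ga$, we have
\[
\|u\|_2^2+\beta\|u\|_q^q\le h(\tau):=(1-\tau)^a+\beta\,\cS_{N,s,q}\,\tau^b(1-\tau)^d .
\]
Equality holds if and only if $u$ is a maximizer for \eqref{GNS}. For each $\tau\in(0,1)$, exactly one function $cQ(\lambda x)$ with $c,\lambda>0$ satisfies the constraint with this value of $\tau$. By Theorems \ref{main} and \ref{near}, it is enough to show that $h$ has at most one local maximum in $(0,1)$.

The derivative $h'$ has the sign of $\beta\,\cS_{N,s,q}\,k(\tau)-a$, where
\[
k(\tau)=\tau^{b-1}(1-\tau)^{d-a}\big(b-(b+d)\tau\big).
\]
Let $t=\tau/(1-\tau)$. The function $k$ is positive exactly when $t<b/d$, and there
\[
\frac{\tau k'(\tau)}{k(\tau)}=b-1-t\Big(d-a+\frac{b+d}{b-dt}\Big).
\]
The right side is concave in $t$. If $b>1$, it is positive at $t=0$, so it changes sign exactly once. If $b\le1$, the bracket exceeds $d-a+1\ge b+d-a>0$, so the right side is negative. Thus, on the interval where it is positive, $k$ either decreases, or first increases and then decreases. Hence $h'$ passes from positive to negative values at most once.
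\end{proof}

\section{Further remarks}
Theorem \ref{LS} also holds for complex valued functions. Hence, in the cases of Theorem \ref{main}, the complex ground states are exactly the functions $e^{i\vartheta}Q(x-x_0)$. For the mass-critical biharmonic equations with $(N,q)=(4,4)$ and $(N,q)=(1,10)$, this identifies a unique profile behind the critical mass of \cite{FIP}.

Our results do not cover every $(N,s,q)$. For the biharmonic equation with an even exponent, we leave open the cubic case in dimensions $5$, $6$ and $7$, and the exponents $q\ge6$ in dimensions $N\ge2$. The criterion \eqref{test} bounds the contribution of all the radial modes at once, and we do not expect it to hold close to the critical exponent, where dilations produce an almost zero mode. For non-even $q$ outside the intervals of Theorem \ref{near}, we prove neither symmetry nor uniqueness.

\begin{thebibliography}{99}
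\bibitem{Al} J. P. Albert, \emph{Positivity properties and stability of solitary-wave solutions of model equations for long waves}, Comm. Partial Differential Equations 17 (1992), 1--22.
\bibitem{AT} C. J. Amick and J. F. Toland, \emph{Homoclinic orbits in the dynamic phase-space analogy of an elastic strut}, European J. Appl. Math. 3 (1992), 97--114.
\bibitem{BFM} G. Baruch, G. Fibich and E. Mandelbaum, \emph{Singular solutions of the biharmonic nonlinear Schr\"odinger equation}, SIAM J. Appl. Math. 70 (2010), 3319--3341.
\bibitem{BFV} J. Bellazzini, R. L. Frank and N. Visciglia, \emph{Maximizers for Gagliardo--Nirenberg inequalities and related non-local problems}, Math. Ann. 360 (2014), 653--673.
\bibitem{BR} A. Blanco-Redondo et al., \emph{Pure-quartic solitons}, Nature Commun. 7 (2016), 10427.
\bibitem{BCSN} D. Bonheure, J.-B. Casteras, E. Moreira dos Santos and R. Nascimento, \emph{Orbitally stable standing waves of a mixed dispersion nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 50 (2018), 5027--5071.
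\bibitem{BL} T. Boulenger and E. Lenzmann, \emph{Blowup for biharmonic NLS}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 503--544.
\bibitem{FIP} G. Fibich, B. Ilan and G. Papanicolaou, \emph{Self-focusing with fourth-order dispersion}, SIAM J. Appl. Math. 62 (2002), 1437--1462.
\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.
\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.
\bibitem{Ishi} M. Ishiwata, \emph{Existence and nonexistence of maximizers for variational problems associated with Trudinger--Moser type inequalities in $\R^N$}, Math. Ann. 351 (2011), 781--804.
\bibitem{IW} M. Ishiwata and H. Wadade, \emph{On the effect of equivalent constraints on a maximizing problem associated with the Sobolev type embeddings in $\R^N$}, Math. Ann. 364 (2016), 1043--1068.
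\bibitem{JZZ} Y. Jiang, X. Zeng and H. S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.
\bibitem{KV} W. D. Kalies and R. C. A. M. VanderVorst, \emph{Multitransition homoclinic and heteroclinic solutions of the extended Fisher--Kolmogorov equation}, J. Differential Equations 131 (1996), 209--228.
\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\De u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.
\bibitem{LS} E. Lenzmann and J. Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, Int. Math. Res. Not. (2021), 15040--15081.
\bibitem{Lieb} E. H. Lieb, \emph{An $L^p$ bound for the Riesz and Bessel potentials of orthonormal functions}, J. Funct. Anal. 51 (1983), 159--165.
\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, I and II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145 and 223--283.
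\bibitem{LM} O. Lopes and M. Mari\c s, \emph{Symmetry of minimizers for some nonlocal variational problems}, J. Funct. Anal. 254 (2008), 535--592.
\bibitem{Lu} H. Lu, \emph{Uniqueness of extremizers and convergence of the Euler--Lagrange iteration for the critical Hardy--Littlewood--Sobolev inequality}, arXiv:2611.08222.
\bibitem{Ng} V. H. Nguyen, \emph{Maximizers for the variational problems associated with Sobolev type inequalities under constraints}, arXiv preprint, 2017.
\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.
\end{thebibliography}

\end{document}
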